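\documentclass[12pt]{article}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{theorem}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\qed}{\hfill \mbox{\raggedright \rule{.07in}{.1in}}}
\newenvironment{proof}{\vspace{1ex}\noindent{\bf Proof}\hspace{0.5em}}{\hfill\qed\vspace{1ex}}
\newenvironment{pfof}[1]{\vspace{1ex}\noindent{\bf Proof of #1}\hspace{0.5em}}{\hfill\qed\vspace{1ex}}

\newcommand{\E}{{\mathbb E}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\eps}{\varepsilon}
\newcommand{\osc}{\operatorname{osc}}

\title{Existence of spectral gaps for nonuniformly hyperbolic flows, including the Lorentz gas}
\author{Claude}
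\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We construct Banach spaces on which the time-$t$ transfer operators of a nonuniformly hyperbolic flow have a spectral gap, and on which multiplication by H\"older functions is bounded. The construction applies to flows modelled by a Young tower with exponential tails whose temporal distance function has polynomial Fourier decay. We verify this condition for contact flows in any dimension and for $C^{1+\alpha}$ expanding semiflows with countably many branches. In particular, the time-one map of the finite horizon Lorentz gas has a spectral gap.
\end{abstract}

\section{Introduction}
\label{sec:intro}

The statistical theory of hyperbolic maps rests largely on spectral gaps. Suppose that the transfer operator has a gap on a Banach space that is closed under multiplication by observables. Then correlations decay exponentially, and perturbation theory supplies Berry--Esseen estimates and large deviations~\cite{HH01}. This approach covers nonuniformly hyperbolic maps with exponential tails~\cite{Young98} and the collision maps of dispersing billiards~\cite{DZ11}.

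For flows, exponential mixing is normally deduced from estimates on a Laplace transform~\cite{AGY06,BV05,Dolgopyat98,Liverani04}, which give no gap for the transfer operators $L_t$ themselves. To our knowledge, such a gap has been obtained only for smooth uniformly expanding or uniformly hyperbolic systems, by microlocal methods; see Tsujii~\cite{Tsujii08,Tsujii10} and Tsujii \& Zhang~\cite{TZ26}. For the finite horizon Lorentz gas, Baladi, Demers \& Liverani~\cite{BDL18} proved exponential mixing and a gap for the generator, and they point out that their method does not give a gap for $L_1$. (See~\cite{DL26} for a recent survey.) Melbourne, Paviato \& Terhesiu~\cite{MPT} single out nonuniformly hyperbolic contact flows, and billiards in particular, as a class to which~\cite{Tsujii10} seems hard to extend. They also find an obstruction: a space with a gap that embeds in $C^\eta$ with $\eta>\frac12$ is cohomologically trivial. In~\cite{MPT2} they obtain decay in norm for semiflows, at the cost of a loss of regularity.

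Here we show that these flows do have a spectral gap. The setting is the symbolic form of a Young tower with exponential tails, cf.~\cite{BBM19}.

Let $F_t$ be a measure-preserving flow or semiflow on a probability space $(\Lambda,\mu)$. Let $\Sigma=A^\Z$, where $A$ is at most countable, with shift $\sigma$. We write $x=(y,z)$ and $x'=(y',z')$, where $y=(x_j)_{j<0}\in\Sigma^-$ is the past and $z=(x_j)_{j\ge0}\in\Sigma^+$ is the future. Let $\nu$ be an invariant probability measure on $\Sigma$ with marginals $\nu^\pm$, and let $J(az)>0$ be the conditional probability that $x_{-1}=a$ given $z$. We call $F_t$ a \emph{Gibbs--Markov flow with exponential tails} if there are $C,\eps>0$ and $\theta\in(0,1)$ such that the following hold for all $n\ge0$.
\begin{itemize}
\item[(G1)] $|\log J(az)-\log J(az')|\le C\theta^n$ if $z_j=z'_j$ for $0\le j<n$.
\item[(G2)] There is a roof function $\varphi:\Sigma\to\R$ with $\inf\varphi>0$ and $\int e^{\eps\varphi}d\nu<\infty$, such that $|\varphi(x)-\varphi(x')|\le C\theta^n$ if $x_j=x'_j$ for $|j|\le n$.
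\item[(G3)] There is a measurable map $\pi:\Sigma\times\R\to\Lambda$ with $\pi(x,u+t)=F_t\pi(x,u)$ for $t\ge0$ and $\pi(x,u+\varphi(x))=\pi(\sigma x,u)$. It sends the restriction of $\nu\times du$ to $\{0\le u<\varphi(x)\}$ to a multiple of $\mu$.
\end{itemize}
By (G1), $\nu$ is ergodic and is comparable, up to a constant factor, to $\nu_0=\nu^-\times\nu^+$. Fix $(y^*,z^*)\in\Sigma$ and define the bounded functions
\begin{align*}
\chi^s(x)&=\sum_{j\ge0}\{\varphi(\sigma^jx)-\varphi(\sigma^j(y^*,z))\},\\
\chi^u(x)&=-\sum_{j\ge1}\{\varphi(\sigma^{-j}x)-\varphi(\sigma^{-j}(y,z^*))\}.
\end{align*}
Local strong stable leaves are the sets where $z$ and $u-\chi^s(x)$ are constant. Local strong unstable leaves are the sets where $y$ and $u-\chi^u(x)$ are constant. Put $\Psi=\chi^s-\chi^u$. The \emph{temporal distance} is
\[
\Delta(x,x')=\Psi(y,z)-\Psi(y',z)-\Psi(y,z')+\Psi(y',z').
\]

Fix $\eta\in(0,1)$. Let $\cA$ consist of the bounded measurable functions $g:\Lambda\to\mathbb C$ such that, for some $K$, the lift $G=g\circ\pi$ satisfies
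\begin{align*}
|G(x,u)-G(x,u')|&\le K|u-u'|^\eta,\\
|G(x,u+\chi^s(x))-G(x',u+\chi^s(x'))|&\le Ke^{-\eta u}\quad\text{if $z=z'$},\\
|G(x,u+\chi^u(x))-G(x',u+\chi^u(x'))|&\le Ke^{\eta u}\quad\ \ \text{if $y=y'$}.
\end{align*}
With $\|g\|_\cA=\sup|g|+\inf K$, this is a Banach algebra invariant under $g\mapsto g\circ F_t$. If $\Lambda$ is a bounded metric space in which orbits are uniformly Lipschitz and strong leaves contract exponentially, then each H\"older space is continuously contained in $\cA$ for $\eta$ small. We regard $v\in L^1(\mu)$ as the functional $\langle v,g\rangle=\int vg\,d\mu$ on $\cA$. The transfer operator and multiplication then extend to $\cA^*$ by $\langle L_tv,g\rangle=\langle v,g\circ F_t\rangle$ and $\langle gv,g'\rangle=\langle v,gg'\rangle$.

\begin{thm}\label{thm:gap}
Let $F_t$ be a Gibbs--Markov flow with exponential tails. Suppose that for some $C,\kappa>0$,
\begin{equation}\label{eq:T}
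\Big|\iint e^{ib\Delta(x,x')}\,d\nu_0(x)\,d\nu_0(x')\Big|\le C|b|^{-\kappa}\quad\text{for all $b\neq0$}.
\end{equation}
Then for each $\eta\in(0,1)$ there are a Banach space $\cB$, continuously embedded in $\cA^*$, and constants $C,c>0$ such that:
\begin{itemize}
\item[(a)] $\cB\cap L^1(\mu)$ is dense in $\cB$, and $(L_t)_{t\ge0}$ is a strongly continuous semigroup on $\cB$;
\item[(b)] $1\in\cB$, and $\|gv\|_\cB\le C\|g\|_\cA\|v\|_\cB$ for all $g\in\cA$, $v\in\cB$;
\item[(c)] $\|L_tv-\langle v,1\rangle1\|_\cB\le Ce^{-ct}\|v\|_\cB$ for all $v\in\cB$, $t\ge0$.
\end{itemize}
\end{thm}

\begin{thm}\label{thm:classes}
Condition~\eqref{eq:T} holds for
\begin{itemize}
\item[(i)] contact flows of any dimension satisfying (C1)--(C3) of Subsection~\ref{sec:contact};
\item[(ii)] $C^{1+\alpha}$ expanding semiflows satisfying (E1), (E2) of Subsection~\ref{sec:semi}.
\end{itemize}
\end{thm}

\begin{thm}\label{thm:billiard}
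Let $F_t$ be the billiard flow, with Liouville measure, of either a planar periodic Lorentz gas with finite horizon or a dispersing table with cusps as in~\cite{CM07}. Then for each $\eta'\in(0,1)$, conclusions (a)--(c) hold with an algebra $\cA$ that continuously contains $C^{\eta'}(\Lambda)$.
\end{thm}

Here the boundary curves are $C^3$ with nonvanishing curvature. The phase space $\Lambda$ has incoming and outgoing vectors identified, and carries the induced length metric.

Property (b) is essential. Without it, a gap could be manufactured from exponential mixing by renorming. With it, the operators $Q_t=L_t-\langle\cdot,1\rangle1$ satisfy
\[
\|Q_{t_n}g_n\cdots Q_{t_1}g_1\|_{\cB\to\cB}\le C^ne^{-c(t_1+\dots+t_n)}\textstyle\prod_j\|g_j\|_\cA ,
\]
so there is decay in all the time gaps simultaneously, and perturbation theory applies. The next result is an example. Applications of this kind to billiard flows were hoped for in~\cite{BDL18}.

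\begin{cor}\label{cor:limit}
Assume the hypotheses of Theorem~\ref{thm:gap} or Theorem~\ref{thm:billiard}. Let $g\in\cA$ be real with mean zero, and let $S_n$ be either $\sum_{j=0}^{n-1}g\circ F_j$ or $\int_0^ng\circ F_t\,dt$. Then $\Gamma(s)=\lim n^{-1}\log\int e^{sS_n}d\mu$ exists and is analytic on an interval $|s|\le s_0$. If $\Gamma''(0)>0$, then
\[
\sup_{r\in\R}\big|\mu(S_n\le r\sqrt n)-{\mathbb P}\big(N(0,\Gamma''(0))\le r\big)\big|=O(n^{-1/2}),
\]
and $n^{-1}\log\mu(S_n\ge rn)\to-\sup_{|s|\le s_0}(sr-\Gamma(s))$ for all small $r>0$.
\end{cor}

There is no conflict with~\cite{MPT}, since the building blocks of $\cB$ are merely square integrable in the flow direction. We make no attempt to optimise $c$.

The proof of Theorem~\ref{thm:gap} uses neither resolvents nor microlocal analysis. Its main point is that, under~\eqref{eq:T}, averaging along stable leaves is a \emph{compact} operation on densities that are constant along unstable leaves. A density carried by the flow waits until it is constant along unstable leaves. It then splits into a compact part and a part with zero stable averages, which observables see less and less as it ages. The norm on $\cB$ contracts during both the waiting and the ageing.

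Several ingredients are borrowed. Our densities resemble the standard families of Chernov and Dolgopyat (see~\cite{CM06}), and the splitting is in the spirit of the martingale-coboundary decomposition used in~\cite{MPT}. The passage to independent symbols follows Zweim\"uller~\cite{Z09} and Korepanov~\cite{K18}. Temporal distance entered the study of mixing rates in~\cite{Chernov98,Dolgopyat98}, and its expression as a symplectic area is in~\cite{KB94,Liverani04}. The operator $K_b$ below is of the type studied in the fractal uncertainty principle~\cite{DJ18}. For contact flows we estimate it by Plancherel's theorem, as in~\cite{Tsujii10}, in the form of the double large sieve~\cite{BI86}.

Throughout, $C$ denotes a constant that may change from line to line, and $\varphi_n=\sum_{j=0}^{n-1}\varphi\circ\sigma^j$.

\section{Proof of Theorem~\ref{thm:gap}}
\label{sec:gap}

\subsection{A normal form}

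For a function $H$ on $\Sigma$ or on a strip $\Sigma\times I$, let $\osc_nH$ be the supremum of $|H(x,u)-H(x',u)|$ over all $u$ and all $x,x'$ with $x_j=x'_j$ for every $j<n$. Define
\[
K_b:L^2(\nu^-)\to L^2(\nu^+),\qquad K_bf(z)=\int e^{ib\Psi(y,z)}f(y)\,d\nu^-(y).
\]

\begin{prop}\label{prop:normal}
Keeping $F_t$ and $\cA$ fixed, we can replace $\Sigma,\nu,\varphi,\pi,\Psi$ by new data satisfying (G3) and the following, with new constants $C,\eps,\kappa>0$, $\theta\in(0,1)$.
\begin{itemize}
\item[(i)] $\nu=P^\Z$ is a product measure. The roof depends only on $(x_j)_{j\le0}$, and $1\le\varphi(x)\le\bar\varphi(x_0)$ where $\int e^{\eps\bar\varphi}dP<\infty$.
\item[(ii)] $\Psi$ is bounded, $\osc_n\Psi\le C\theta^n$, and $\varphi+\Psi\circ\sigma-\Psi$ depends only on $z$.
\item[(iii)] If $\|g\|_\cA\le1$, then $G=g\circ\pi$ satisfies $|G(x,u)-G(x,u')|\le|u-u'|^\eta$ and
\begin{align*}
|G(x,u)-G(x',u)|&\le e^{\eta(u-n)}&&\text{if $x_j=x_j'$ for all $j<n$},\\
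|G(x,u+\Psi(x))-G(x',u+\Psi(x'))|&\le e^{-\eta u}&&\text{if $z=z'$}.
\end{align*}
\item[(iv)] $\|K_b\|\le C|b|^{-\kappa}$ for all $b\ne0$.
\end{itemize}
\end{prop}

\begin{proof}
We start with the original data. By telescoping, $\varphi^u=\varphi+\chi^u\circ\sigma-\chi^u$ depends only on $(x_j)_{j\le0}$, and $\varphi^u+\Psi\circ\sigma-\Psi$ depends only on $z$. By (G2), $\osc_n\chi^u\le C\theta^n$. Also $\osc_n\chi^s\le C\theta^{n/2}$: compare the two series term by term for $j\le n/2$, and use the size of the terms for $j>n/2$. The integral in~\eqref{eq:T} is the squared Hilbert--Schmidt norm of $K_b^*K_b$, so $\|K_b\|^4\le C|b|^{-\kappa}$.

Choose $N$ with $N\inf\varphi\ge1+2|\chi^u|_\infty$. For a finite word $w$, let $w_*$ denote push-forward by $z\mapsto wz$. We claim that there are $\rho<1$ and weights $P(w)\ge0$, vanishing for $|w|<N$, such that
\begin{equation}\label{eq:words}
\nu^+=\sum_wP(w)\,w_*\nu^+,\qquad P(w)\le C\rho^{|w|}\nu[w].
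\end{equation}
Let $q=\frac12(1-\theta)$ and $K=C/q$, with $C$ as in (G1). Set $\psi_\emptyset=1$ and, inductively,
\[
\tilde\psi_{wa}(z)=\psi_w(az)J(az),\qquad \psi_{wa}=\tilde\psi_{wa}-P(wa),
\]
where $P(wa)=q\inf\tilde\psi_{wa}$ if $|wa|\ge N$ and $P(wa)=0$ otherwise. We measure Lipschitz constants as in (G1). If $\log\psi_w$ has constant at most $K$, then $\log\tilde\psi_{wa}$ has constant at most $\theta K+C=(1-q)K$, so $\log\psi_{wa}$ has constant at most $K$. It follows that $\psi_{wa}\le\rho\tilde\psi_{wa}$ for $|wa|\ge N$, where $\rho=1-qe^{-K}$. Hence $P(w)$ and $\int\psi_w\,d\nu^+$ are at most $C\rho^{|w|}\nu[w]$. Iterating the identity
\[
w_*(\psi_w\nu^+)=\sum_a\big\{P(wa)(wa)_*\nu^++(wa)_*(\psi_{wa}\nu^+)\big\}
\]
proves~\eqref{eq:words}. In particular, $P$ is a probability.

Let $\tilde\Sigma$ be the shift space whose symbols are the words with $P(w)>0$, and let $\tilde\nu=P^\Z$. Let $\iota:\tilde\Sigma\to\Sigma$ be concatenation, with the word $\tilde x_0$ starting at position $0$. By~\eqref{eq:words}, $\iota_*\tilde\nu$ has future marginal $\nu^+$. The measure
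\[
\nu'=\sum_{j\ge0}\sigma^j_*\iota_*\big(\tilde\nu|_{\{|\tilde x_0|>j\}}\big)
\]
is finite and $\sigma$-invariant, and its future marginal is absolutely continuous with respect to $\nu^+$. By ergodicity, $\nu'$ is a multiple of $\nu$. In particular $\iota_*\tilde\nu\le C\nu$. Define
\[
\tilde\varphi(\tilde x)=\varphi^u_{|\tilde x_0|}(\iota\tilde x),\qquad
\tilde\pi(\tilde x,u)=\pi(\iota\tilde x,u+\chi^u(\iota\tilde x)),\qquad
\tilde\Psi=\Psi\circ\iota .
\]
Then $\tilde\varphi\ge1$. Condition (G3) holds because $\nu'$ is a multiple of $\nu$, and because the change of time coordinate only replaces one fundamental domain by another.

Let $\bar\varphi(a)=\sup_{x_0=a}\varphi$. Since $J(az)\le C\nu[a]$, the number $M_\eps=\sup_z\sum_aJ(az)e^{\eps\bar\varphi(a)}$ tends to $1$ as $\eps\to0$. Thus
\[
\sum_wP(w)e^{\eps\sum_j\bar\varphi(w_j)}\le C\sum_n(\rho M_\eps)^n<\infty
\]
for small $\eps$, which gives (i). Part (ii) is inherited from the original data. Part (iii) restates the definition of $\cA$; for the middle inequality use $\tilde\pi(\tilde x,u)=\tilde\pi(\sigma^n\tilde x,u-\tilde\varphi_n(\tilde x))$ and $\tilde\varphi_n\ge n$. Finally, the marginals of $\iota_*\tilde\nu$ are at most $C\nu^\pm$. Taking conditional expectations given the concatenated past and future shows that $\|\tilde K_b\|\le C\|K_b\|$.
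\end{proof}

For the rest of this section we use the new data. Let $m=\nu\times du$. For functions on $\Sigma\times\R$, let $\E_n$ denote integration over the coordinates $x_j$, $j\ge n$, with $u$ fixed. Define the stable average
\[
\E^sV(y,z,u)=\int V\big(y',z,u+\Psi(y',z)-\Psi(y,z)\big)\,d\nu^-(y').
\]
This is the conditional expectation given $(z,u-\Psi(x))$.

\begin{prop}\label{prop:weak}
$F_t$ is weak mixing.
\end{prop}

\begin{proof}
The suspension flow is ergodic. If it has a nonzero eigenfrequency $b$, then $h\circ\sigma=e^{ib\varphi}h$ a.e.\ for some measurable $h$ with $|h|=1$. Now $h\circ\sigma^n=e^{ib\varphi_n}h$, and $\varphi_n$ depends only on $(x_j)_{j<n}$. Hence $|h-\E_0h|_2=|h-\E_nh|_2\to0$, so $h$ depends only on $y$. The same argument, with time reversed and with roof $\varphi+\Psi\circ\sigma-\Psi$, shows that $he^{ib\Psi}$ depends only on $z$. So $e^{ijb\Psi}$ is a function of $y$ times a function of $z$ for each $j\in\Z$. Then $\|K_{jb}\|=1$ for all $j$, contrary to Proposition~\ref{prop:normal}(iv).
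\end{proof}

\subsection{Smoothing and re-expansion}

Set $u_0=1+2|\Psi|_\infty$. Choose $\delta>0$, and then $\beta\in(0,\delta/2]$, so that
\begin{equation}\label{eq:const}
4\delta\le\eta,\qquad e^{-4\delta}\ge\max\{\theta^\eta,\theta^{\kappa/(2+\kappa)}\},\qquad \int e^{4\beta\bar\varphi}\,dP\le e^{4\delta}.
\end{equation}
For $V:\Sigma\times\R\to\mathbb C$, define
\[
\|V\|=\bigg(\int_{\Sigma^-}\Big(\int_{\Sigma^+}|e^{-\beta u}V(y,z,u)|_{L^2(du)}^4\,d\nu^+\Big)^{1/2}d\nu^-\bigg)^{1/2},
\]
and for real $l\ge0$,
\[
\|V\|_{(l)}=\|V\|+\sup_{n\ge0}e^{2\delta(n-l)}\|V-\E_nV\|.
\]
Each $\E_n$ is a contraction for $\|\;\|$, and $\|V\|_{(l)}$ is nonincreasing in $l$. If $V$ vanishes for $u>u_0$, then $|V|_{L^1(m)}\le C\|V\|$. In that case we define $[V]\in\cA^*$ by
\[
\langle[V],g\rangle=\int V\;g\circ\pi\,dm .
\]
By (G3), $[V]$ is given by a density in $L^1(\mu)$.

Let $\cH$ be the space of functions $f=f(y,u)$, independent of $z$, that vanish for $u>0$ and have $\|f\|<\infty$. Note that $\|f\|_{(l)}=\|f\|=|e^{-\beta u}f|_2$. Let $\cH_0$ be the subspace of functions that also vanish for $u\le-1$.

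\begin{prop}\label{prop:smooth}
For $f\in\cH_0$, the function $\E^sf$ vanishes for $|u|>u_0$. The operator $f\mapsto\E^sf$ is compact from $\cH_0$ to the norm $\|\;\|_{(0)}$.
\end{prop}

\begin{proof}
The support statement is clear. The weight $e^{-\beta u}$ is comparable to $1$ on $[-u_0,u_0]$, so we may take $\beta=0$ in this proof. Let $|f|_2\le1$. Write
\[
\E^sf(x,u)=Wf(z,u-\Psi(x)),\qquad Wf(z,u)=\int f(y,u+\Psi(y,z))\,d\nu^-(y).
\]
For any $h\in L^2(\nu^-\times du)$ we have $\sup_z|Wh(z,\cdot)|_2\le|h|_2$. Consequently
\begin{equation}\label{eq:interp}
\|\E^sh\|\le|Wh|_{L^2(\nu^+\times du)}^{1/2}\,|h|_2^{1/2}.
\end{equation}
Taking Fourier transforms in $u$ gives $\widehat{Wf}(\cdot,b)=K_b\hat f(\cdot,b)$. For $B\ge1$, let $f_B$ be the part of $f$ with frequencies $|b|\le B$. By Plancherel's theorem, Proposition~\ref{prop:normal}(iv) and~\eqref{eq:interp},
\[
|W(f-f_B)|_2\le CB^{-\kappa},\qquad\|\E^s(f-f_B)\|\le CB^{-\kappa/2}.
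\]
The operator $f\mapsto Wf_B$ on $\cH_0$ has kernel $k_B(u+\Psi(y,z)-u')$, with $k_B\in L^2(\R)$ and $u'\in[-1,0]$. So it is Hilbert--Schmidt. Hence $W:\cH_0\to L^2(\nu^+\times du)$ is compact, and by~\eqref{eq:interp}, $\E^s$ is compact from $\cH_0$ to $\|\;\|$.

Translating $f_B$ by $r$ changes it by at most $B|r|$ in $L^2$. Therefore, if $x_j=x'_j$ for $j<n$,
\[
|\E^sf_B(x,\cdot)-\E^sf_B(x',\cdot)|_2\le2B\osc_n\Psi\le CB\theta^n.
\]
Take $B=\theta^{-2n/(2+\kappa)}$. By~\eqref{eq:const},
\[
\|\E^sf-\E_n\E^sf\|\le C(B^{-\kappa/2}+B\theta^n)\le Ce^{-4\delta n}.
\]
The left side is also at most $2\|\E^sf\|$. The geometric mean of the two bounds gives $\|\E^sf\|_{(0)}\le C\|\E^sf\|^{1/2}$ on the unit ball of $\cH_0$. Compactness for $\|\;\|_{(0)}$ follows.
\end{proof}

\begin{prop}\label{prop:expand}
Let $l\ge0$. Suppose that $V$ vanishes for $u>u_0$ and that $\|V\|_{(l)}<\infty$.

\vspace{1ex}
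\noindent(i) Suppose that $|H|\le K$ and $\osc_nH\le Ke^{2\delta(l-n)}$ for all $n\ge0$, on a strip outside which $V$ vanishes. Then $\|HV\|_{(l)}\le3K\|V\|_{(l)}$.

\vspace{1ex}
\noindent(ii) $L_l[V]=[f]$ for some $f\in\cH$ with $\|f\|\le Ce^{\delta l}\|V\|_{(l)}$.
\end{prop}

\begin{proof}
(i) The function $\E_nH\,\E_nV$ is fixed by $\E_n$. Hence
\[
\|HV-\E_n(HV)\|\le2\|HV-\E_nH\,\E_nV\|\le2(\osc_nH)\|V\|+2K\|V-\E_nV\|,
\]
and the result follows.

\vspace{1ex}
\noindent(ii) Let $n_0=\lceil l+u_0\rceil$. Put $V_{n_0}=\E_{n_0}V$, and $V_n=\E_nV-\E_{n-1}V$ for $n>n_0$. Then $V=\sum_{n\ge n_0}V_n$ and $\|V_n\|\le Ce^{2\delta(l-n)}\|V\|_{(l)}$. Define $f_n$ by
\[
f_n\big(\sigma^nx,\,u+l-\varphi_n(x)\big)=V_n(x,u).
\]
Both $V_n$ and $\varphi_n$ depend only on the coordinates $x_j$ with $j<n$, so $f_n$ is independent of $z$. It vanishes for $u>0$ because $u_0+l-\varphi_n\le0$. The change of variables preserves $m$, so $[f_n]=L_l[V_n]$ by (G3). By H\"older's inequality in $z$, independence and~\eqref{eq:const},
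\[
\|f_n\|\le|e^{\beta\varphi_n}e^{-\beta u}V_n|_{L^2(m)}\le\Big|\exp\Big(\beta\sum_{j=0}^{n-1}\bar\varphi(x_j)\Big)\Big|_{L^4(\nu^+)}\|V_n\|\le e^{\delta n}\|V_n\|.
\]
Take $f=\sum_{n\ge n_0}f_n$.
\end{proof}

\subsection{The Banach space}

For $l\ge0$, let $\cD_l$ be the Banach space of functions $V$ that vanish for $|u|>u_0$ and satisfy $\E^sV=0$ and $\|V\|_{(l)}<\infty$. Define $\cB$ to be the set of functionals
\begin{equation}\label{eq:atoms}
v=[f]+\sum_{i=1}^\infty L_{l_i}[V_i],\qquad f\in\cH,\quad l_i\ge0,\quad V_i\in\cD_{l_i},
\end{equation}
for which
\[
\|f\|+\sum_ie^{-\delta l_i}\|V_i\|_{(l_i)}<\infty .
\]
The norm $\|v\|_\cB$ is the infimum of this quantity over all representations~\eqref{eq:atoms}.

\begin{prop}\label{prop:module}
$\cB$ is a Banach space, continuously embedded in $\cA^*$. The functionals $[f]$, $f\in\cH$, are dense in $\cB$, and Theorem~\ref{thm:gap}(b) holds.
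\end{prop}

\begin{proof}
Let $\|g\|_\cA\le1$ and $G=g\circ\pi$. Fix a past $y^*$ and set
\[
G_l(x,u)=G(x,u+l),\qquad G_l^s(x,u)=G\big(y^*,z,u+l-\Psi(y,z)+\Psi(y^*,z)\big).
\]
By Proposition~\ref{prop:normal}(ii),(iii) and~\eqref{eq:const}, on the strip $|u|\le u_0$ we have
\begin{equation}\label{eq:split}
|G_l-G_l^s|\le Ce^{-4\delta l},\qquad \osc_nG_l+\osc_nG_l^s\le C\min\{1,e^{4\delta(l-n)}\}.
\end{equation}

Let $V\in\cD_l$. Since $G_l^s$ is a function of $(z,u-\Psi(x))$, we have $\E^s(G_l^sV)=0$. Hence
\[
|\langle L_l[V],g\rangle|=\Big|\int V(G_l-G_l^s)\,dm\Big|\le Ce^{-4\delta l}\|V\|.
\]
So~\eqref{eq:atoms} converges in $\cA^*$ and $\|v\|_{\cA^*}\le C\|v\|_\cB$. Thus $\cB$ is the quotient of an $\ell^1$-sum of Banach spaces by a closed subspace, and is complete. Finite sums in~\eqref{eq:atoms} are dense, and they have the form $[f]$ by Proposition~\ref{prop:expand}(ii).

The indicator function of $\{-\varphi(\sigma^{-1}x)\le u<0\}$ lies in $\cH$. By (G3), it represents a positive multiple of $1$. So $1\in\cB$.

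It remains to multiply each term of~\eqref{eq:atoms} by $g$. For $f\in\cH$ we have $g[f]=[Gf]$, and $\osc_nG\le e^{-\eta n}$ on $u\le0$. Proposition~\ref{prop:expand} with $l=0$ gives $\|g[f]\|_\cB\le C\|f\|$. For $V\in\cD_l$, write
\[
gL_l[V]=L_l[G_l^sV]+L_l[HV],\qquad H=G_l-G_l^s .
\]
By~\eqref{eq:split} and Proposition~\ref{prop:expand}(i), $G_l^sV\in\cD_l$ with $\|G_l^sV\|_{(l)}\le C\|V\|_{(l)}$. Also by~\eqref{eq:split},
\[
\osc_nH\le C\min\{e^{-4\delta l},e^{4\delta(l-n)}\}\le Ce^{-2\delta l}e^{2\delta(l-n)},
\]
so $\|HV\|_{(l)}\le Ce^{-2\delta l}\|V\|_{(l)}$. By Proposition~\ref{prop:expand}(ii), $\|L_l[HV]\|_\cB\le Ce^{-\delta l}\|V\|_{(l)}$. Altogether, $\|gL_l[V]\|_\cB\le Ce^{-\delta l}\|V\|_{(l)}$, as required.
\end{proof}

\begin{prop}\label{prop:qc}
For $t\ge0$ we have $\|L_t\|_{\cB\to\cB}\le Ce^{\delta t}$. Moreover, $L_t$ maps the unit ball of $\cB$ into the $Ce^{-\beta t}$-neighbourhood of a compact set.
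\end{prop}

\begin{proof}
If $V\in\cD_l$ then $V\in\cD_{l+t}$, and
\[
\|L_tL_l[V]\|_\cB\le e^{-\delta t}e^{-\delta l}\|V\|_{(l)}.
\]
So the sum in~\eqref{eq:atoms} is contracted by $e^{-\delta t}$.

Now let $f\in\cH$. For integers $0\le j\le t$, put $f_j(y,u)=f(y,u-j)1_{(-1,0]}(u)$. Then $f_j\in\cH_0$ and $\|f_j\|\le e^{-\beta j}\|f\|$. The remaining part of $f$ is supported in $u\le-t$. Let $f'$ be its translate by $t$, so that $f'\in\cH$ and $\|f'\|\le e^{-\beta t}\|f\|$. We obtain
\[
L_t[f]=[f']+\sum_{0\le j\le t}L_{t-j}[f_j-\E^sf_j]+\sum_{0\le j\le t}L_{t-j}[\E^sf_j].
\]
By Proposition~\ref{prop:smooth}, $f_j-\E^sf_j$ lies in $\cD_{t-j}$ with norm at most $C\|f_j\|$. Since $\beta\le\delta/2$, the first sum has $\cB$-norm at most
\[
C\sum_{0\le j\le t}e^{-\delta(t-j)}e^{-\beta j}\|f\|\le Ce^{-\beta t}\|f\|.
\]
By Propositions~\ref{prop:smooth} and~\ref{prop:expand}(ii), the second sum defines a compact operator $\cH\to\cB$ of norm at most $Ce^{\delta t}$.
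\end{proof}

\begin{pfof}{Theorem~\ref{thm:gap}}
Part (b) and the density statement in (a) are contained in Proposition~\ref{prop:module}. For $f\in\cH$ and $0\le t\le1$, Proposition~\ref{prop:expand}(ii) with $l=0$ gives
\[
\|L_t[f]-[f]\|_\cB\le C\|f(\cdot,\cdot-t)-f\|\to0\quad\text{as $t\to0$}.
\]
Strong continuity follows by density and the bound on $\|L_t\|$.

Nussbaum's formula~\cite{Nussbaum70} states that the essential spectral radius of a bounded operator $L$ is $\lim r_n^{1/n}$, where $r_n$ is the infimum of the radii $r$ such that finitely many $r$-balls cover the image of the unit ball under $L^n$. By Proposition~\ref{prop:qc}, $L_1$ has essential spectral radius at most $e^{-\beta}$. Let $\Pi$ be the spectral projection of $L_1$ for the part of the spectrum of modulus at least $1$. It has finite rank, and $\|L_n(I-\Pi)\|\le Ce^{-cn}$ for some $c>0$.

Let $v=[f]$ with $\langle v,1\rangle=0$. By Proposition~\ref{prop:weak}, $|\langle L_nv,g\rangle|\to0$ in the Ces\`aro sense for each $g\in\cA$. The same is then true for $\Pi v$. As $\cA$ separates the points of the finite-dimensional range of $\Pi$, it follows that $\|L_n\Pi v\|_\cB\to0$ in the Ces\`aro sense. All eigenvalues of $L_1$ on this range have modulus at least $1$, so $\Pi v=0$. Since $L_11=1$, density gives $\Pi v=\langle v,1\rangle1$ for all $v\in\cB$. This proves (c) for integer times. The general case follows from $L_t-\Pi=L_{t-n}(L_n-\Pi)$ with $n=\lfloor t\rfloor$.
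\end{pfof}

\section{Proof of Theorem~\ref{thm:classes}}
\label{sec:classes}

We return to the data of Section~\ref{sec:intro}. For fixed $x'$, the function $e^{ib\Delta(x,x')}$ is $e^{ib\Psi(y,z)}$ times unimodular functions of $y$ and of $z$. So it suffices to find $C,\kappa>0$ such that, for large $b$,
\begin{equation}\label{eq:cut}
\Big|\int e^{ib\Psi(y,z)}f(y)h(z)\,d\nu_0\Big|\le Cb^{-\kappa}\quad\text{whenever $|f|,|h|\le1$}.
\end{equation}

\subsection{Contact flows}
\label{sec:contact}

Let $F_t$ be a Gibbs--Markov flow with exponential tails. Let $\lambda$ be a $C^2$ one-form on an open subset of $\R^k\times\R^k$, with $d\lambda$ nondegenerate. We suppose that there are $\alpha\in(0,1)$ and $k$-dimensional discs $\gamma^u_y$ ($y\in\Sigma^-$) and $\gamma^s_z$ ($z\in\Sigma^+$), all inside one compact subset of the domain of $\lambda$, with the following properties.
\begin{itemize}
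\item[(C1)] The discs $\gamma_y^u$ and $\gamma_z^s$ are graphs over convex subsets of the first and second factor respectively. The graph functions are uniformly $C^{1+\alpha}$, with Lipschitz constants bounded by a number less than $1$. Each $\gamma^u_y$ meets each $\gamma^s_z$, at a point $p(y,z)$. The map $p$ is measurable and $p_*\nu\le C\,\mathrm{Leb}$.
\item[(C2)] For each $\rho\in(0,1)$ there is a set $\Sigma_\rho$ with $\nu(\Sigma\setminus\Sigma_\rho)\le C\rho^\alpha$ such that, if $x,x'\in\Sigma_\rho$ and $|p(x)-p(x')|\le\rho$, then the tangent spaces $T_{p(x)}\gamma^u_y$ and $T_{p(x')}\gamma^u_{y'}$ are within $C\rho^\alpha$ of each other. The same holds for stable discs.
\item[(C3)] If $z=z'$, then $\chi^s(x')-\chi^s(x)=-\int_\gamma\lambda$ for every path $\gamma$ in $\gamma_z^s$ from $p(x)$ to $p(x')$. The same holds for $\chi^u$ and paths in $\gamma^u_y$ when $y=y'$.
\end{itemize}
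Condition (C1) is the product structure at the base of a Young tower for a smooth invariant measure. Condition (C2) is a weak form of H\"older continuity of the invariant directions on that base. Condition (C3) says that the strong leaves are tangent to the kernel of the contact form $du+\lambda$. No smoothness of the holonomies is assumed.

\begin{pfof}{Theorem~\ref{thm:classes}(i)}
Define $\rho$ by $b\rho^{2+\alpha/2}=1$. Choose $\omega\in C_c^\infty(\R^{2k})$, $\omega\ge0$, with support of diameter at most $1$, whose translates by some lattice sum to $1$. For $j$ in this lattice, put $\omega_j(q)=\omega(q/\rho-j)$. Let $Y_j\subset\Sigma^-$ and $Z_j\subset\Sigma^+$ be the projections of $\{x\in\Sigma_\rho:\omega_j(p(x))\neq0\}$. They are nonempty for $O(\rho^{-2k})$ values of $j$. Since $\nu_0\le C\nu$, the integral in~\eqref{eq:cut} equals
\[
\sum_jI_j+O(\rho^\alpha),\qquad I_j=\int_{Y_j\times Z_j}\omega_j(p)\,e^{ib\Psi}fh\,d\nu_0 .
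\]

Fix $j$, and fix $(y_0,z_0)\in\Sigma_\rho$ such that $p_0=p(y_0,z_0)$ satisfies $\omega_j(p_0)\ne0$. Let $E^s$ and $E^u$ be the tangent spaces of the two discs at $p_0$. Applying (C3) to loops shows that they are Lagrangian for $d\lambda_{p_0}$. They are uniformly transverse, so we can identify each of them with $\R^k$, with uniformly bounded distortion, in such a way that $d\lambda_{p_0}(\xi,\zeta)=\xi\cdot\zeta$ for $\xi\in E^s$, $\zeta\in E^u$.

Let $(y,z)\in Y_j\times Z_j$. Both $\gamma_y^u$ and $\gamma_z^s$ pass within $\rho$ of $p_0$, so $|p(y,z)-p_0|\le C\rho$ by (C1). In particular $\nu_0(Y_j\times Z_j)\le C\rho^{2k}$. By (C1) and (C2), at distance $O(\rho)$ from $p_0$ the tangent spaces of these discs are within $C\rho^\alpha$ of $E^u$ and $E^s$ respectively. Let $\xi(y)$ be the $E^s$-component of $p(y,z_0)-p_0$, and let $\zeta(z)$ be the $E^u$-component of $p(y_0,z)-p_0$. Then
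\begin{equation}\label{eq:linear}
p(y,z)=p_0+\xi(y)+\zeta(z)+O(\rho^{1+\alpha}).
\end{equation}

Join the points $p(y_0,z_0)$, $p(y,z_0)$, $p(y,z)$, $p(y_0,z)$ cyclically by arcs in the discs, each arc being the lift of a straight segment. By (C3), the integral of $\lambda$ round this loop is $\Delta((y,z),(y_0,z_0))$. Parametrised by $[0,1]$, each arc is within $C\rho^{1+\alpha}$ in $C^1$ of the corresponding side of the parallelogram at $p_0$ spanned by $\xi(y)$ and $\zeta(z)$. Expand $\lambda$ about $p_0$. The constant term integrates to zero, and the second order remainder contributes $O(\rho^3)$. The linear term gives the same value as on the parallelogram, up to $O(\rho^{2+\alpha})$. Therefore
\[
\Psi(y,z)=\Psi(y,z_0)+\Psi(y_0,z)-\Psi(y_0,z_0)+\xi(y)\cdot\zeta(z)+O(\rho^{2+\alpha}).
\]
Now $b\rho^{2+\alpha}=\rho^{\alpha/2}$, and $\omega_j(p)=\omega_j(p_0+\xi+\zeta)+O(\rho^\alpha)$ by~\eqref{eq:linear}. By Fourier inversion for $\omega$, the function $\omega_j(p_0+\xi+\zeta)$ is a superposition, of bounded total mass, of products of unimodular functions of $\xi$ and of $\zeta$. Hence
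\begin{equation}\label{eq:Ij}
|I_j|\le C\rho^{2k+\alpha/2}+C\sup\Big|\iint e^{ib\xi\cdot\zeta}\,d\tau_1(\xi)\,d\tau_2(\zeta)\Big| .
\end{equation}
The supremum is over complex measures with $|\tau_i|\le m_i$, where $m_1=\xi_*(\nu^-|_{Y_j})$ and $m_2=\zeta_*(\nu^+|_{Z_j})$.

The measures $m_i$ are supported in a ball of radius $C\rho$ about $0$, and the product of their masses is at most $C\rho^{2k}$. Let $r=(b\rho)^{-1}=\rho^{1+\alpha/2}$. By~\eqref{eq:linear} and (C1), for any cubes $Q_1,Q_2$ of side $r$,
\begin{equation}\label{eq:cubes}
m_1(Q_1)\,m_2(Q_2)\le Cr^{2k}.
\end{equation}
Let $\phi$ be the uniform probability density on the centred cube of side $c_0r$. For a small constant $c_0$, we have $\hat\phi(b\xi)\ge\frac12$ on the supports of $m_i$ and $m_i*\phi$. Convolving one of the measures $\tau_i$ with $\phi$ multiplies the integrand in~\eqref{eq:Ij} by $\hat\phi(b\,\cdot)$ in the other variable. We do this for each variable in turn and divide out the factors. The double integral then equals
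\[
\iint e^{ib\xi\cdot\zeta}g_1(\xi)g_2(\zeta)\,d\xi\,d\zeta,\qquad\text{where }|g_i|\le2\,m_i*\phi .
\]
By~\eqref{eq:cubes}, $|g_1|_\infty|g_2|_\infty\le C$. Also $|g_1|_1|g_2|_1\le C\rho^{2k}$. By Plancherel's theorem, the double integral is at most $Cb^{-k/2}|g_1|_2|g_2|_2\le Cb^{-k/2}\rho^k$. Summing~\eqref{eq:Ij} over $j$,
\[
\sum_j|I_j|\le C\rho^{\alpha/2}+C(b\rho^2)^{-k/2}\le C\rho^{\alpha/4}.
\]
This proves~\eqref{eq:cut}.
\end{pfof}

\subsection{Expanding semiflows}
\label{sec:semi}

Let $T$ be a full branch map of $[0,1]$ with at most countably many $C^{1+\alpha}$ inverse branches $h_a$. Let $F_t$ be the suspension semiflow with roof $\varphi$, where $\inf\varphi>0$. We assume:
\begin{itemize}
\item[(E1)] $\sup_a|h_a'|_\infty<1$. The $\alpha$-H\"older constants of $\log|h_a'|$ and the $C^\alpha$ norms of $(\varphi\circ h_a)'$ are uniformly bounded. For some $\eps>0$,
\[
\sum_a\big(|h_a'|_\infty^{1-\eps}+e^{\eps|\varphi\circ h_a|_\infty}|h_a'|_\infty\big)<\infty .
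\]
\item[(E2)] There is no $C^1$ function $\psi$ such that $\varphi\circ h_a+\psi\circ h_a-\psi$ is constant for each $a$.
\end{itemize}
Condition (E2) is the nonintegrability condition of~\cite{AGY06,BV05}. Identify points of $[0,1]$ with their itineraries $z$, and let $\nu^+$ be the absolutely continuous invariant probability measure. Its density is H\"older and bounded below, so the natural extension satisfies (G1)--(G3).

\begin{pfof}{Theorem~\ref{thm:classes}(ii)}
For a word $w$ of length $N$, write $h_w=h_{w_1}\circ\dots\circ h_{w_N}$. Here $\chi^s=0$, and
\[
X(y,z)=\partial_z\Psi(y,z)=\sum_{j\ge1}(\varphi\circ h_{y_{-j}\cdots y_{-1}})'(z)
\]
is bounded in $C^\alpha$ as a function of $z$, uniformly in $y$. It satisfies
\begin{equation}\label{eq:X}
X(yw,z)=(\varphi_N\circ h_w)'(z)+h_w'(z)X(y,h_wz).
\end{equation}
If $X$ were independent of $y$, its primitive would violate (E2). So for some $y,y'$, the difference $X(y,\cdot)-X(y',\cdot)$ is bounded away from zero on an interval. Choose $w$ with $h_w[0,1]$ inside that interval. By~\eqref{eq:X}, $\inf_z|X(yw,z)-X(y'w,z)|>0$. Truncating these two pasts, we obtain $D>0$ and words $w^1,w^2$ of a common length $N$ such that
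\[
|X(yw^1,z)-X(y'w^2,z)|>2D\quad\text{for all $y,y',z$}.
\]

Let $\nu_z$ be the conditional law of the past given $z$. Let $J_N(wz)$ be the $\nu_z$-probability that the past ends with $w$, and put
\[
q(r)=\sup_{z,s}\nu_z\{y:|X(y,z)-s|\le r\}.
\]
For $r\le D$, each of these events excludes one of the endings $w^1,w^2$. By~\eqref{eq:X},
\[
q(r)\le\sup_{z,i}\sum_{|w|=N,\ w\ne w^i}J_N(wz)\,q\big(r/|h_w'(z)|\big).
\]
Now $J_N(wz)\le C|h_w'(z)|$ and $\inf_zJ_N(w^iz)>0$. By (E1) and dominated convergence, there is $\kappa\in(0,1)$ such that
\[
\rho=\sup_{z,i}\sum_{|w|=N,\ w\neq w^i}J_N(wz)|h_w'(z)|^{-\kappa}<1.
\]
For any $r_0>0$, the finite number $M=\sup_{r\ge r_0}q(r)r^{-\kappa}$ therefore satisfies $M\le\max\{\rho M,D^{-\kappa}\}$. Hence $q(r)\le(r/D)^\kappa$ for all $r>0$.

Divide $[0,1]$ into intervals $I$ of length $\ell\asymp b^{-1/(1+\alpha/2)}$. For $z,z_0\in I$,
\[
b\Psi(y,z)=b\Psi(y,z_0)+bX(y,z_0)(z-z_0)+O(\ell^{\alpha/2}).
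\]
Expand the square below and integrate in $z$. Using $\nu^-\le C\nu_{z_0}$, we find for $|f|\le1$ that
\begin{align*}
\frac1\ell\int_I|K_bf|^2\,dz&\le C\ell^{\alpha/2}+C\iint\min\Big\{1,\frac1{b\ell|X(y,z_0)-X(y',z_0)|}\Big\}\,d\nu^-d\nu^-\\
&\le C\ell^{\alpha/2}+C(b\ell)^{-\kappa/2}.
\end{align*}
Since $b\ell\asymp\ell^{-\alpha/2}$ and $\nu^+\le C\,\mathrm{Leb}$, summing over $I$ gives~\eqref{eq:cut}.
\end{pfof}

\section{Proof of Theorem~\ref{thm:billiard} and Corollary~\ref{cor:limit}}
\label{sec:billiard}

Let $S$ be the collision space, with the usual coordinates $(r,\phi)$. If there are cusps, remove a neighbourhood of each of them as in~\cite{CM07}. Let $T:S\to S$ be the first return map of the flow and $\tau$ the return time. Then $0<\inf\tau\le\sup\tau<\infty$; for cusps, see~\cite[Section~3.2]{BM08}.

The map $T$ is modelled by a Young tower with exponential tails. This is proved in~\cite{Young98,Chernov99} for the Lorentz gas and in~\cite{CM07} for cusps; see~\cite{CM06} for the properties of the invariant curves. We use the following facts.
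\begin{itemize}
\item[(B1)] There are a family of disjoint local unstable curves and a family of disjoint local stable curves, bounded away from $\phi=\pm\frac\pi2$. All of them fully cross a rectangle bounded by two curves from each family. They are uniformly $C^{1,1}$, with slopes $d\phi/dr$ in $[C^{-1},C]$ and $[-C,-C^{-1}]$ respectively. For $n\ge0$, the map $T^n$ is smooth on stable curves and $T^{-n}$ is smooth on unstable curves, and the images have length at most $C\theta^n$.
\item[(B2)] On the set $Y$ of intersection points of the two families there is an induced map $T^R:Y\to Y$, Markov with countably many full branches and with bounded distortion. Its SRB measure $\mu_Y$ satisfies $\int e^{\eps R}d\mu_Y<\infty$, and $\sum_{j\ge0}T^j_*(\mu_Y|_{\{R>j\}})$ is a multiple of $\cos\phi\,dr\,d\phi$.
\end{itemize}

\begin{pfof}{Theorem~\ref{thm:billiard}}
Coding $T^R$ by itineraries gives a map $p:\Sigma\to Y$ and a measure $\nu$ satisfying (G1), with $p_*\nu=\mu_Y\le C\,\mathrm{Leb}$. The past $y$ determines the unstable curve through $p(y,z)$, and the future $z$ determines the stable curve. Set $\varphi=(\sum_{j<R}\tau\circ T^j)\circ p$ and $\pi(x,u)=F_up(x)$. Then (G3) holds, $\inf\varphi>0$, and $\varphi$ has an exponential moment.

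Write $(q,v)$ for position and velocity. The contact form $v\cdot dq$ restricts on $S$ to $\lambda=\sin\phi\,dr$, for a suitable orientation of $\phi$. The form $d\lambda$ is nondegenerate near $Y$. The first variation formula for length gives $d\tau=T^*\lambda-\lambda$. Hence, if $\gamma$ is an arc from $p$ to $p'$ on which $T^n$ is smooth,
\begin{equation}\label{eq:variation}
\sum_{j=0}^{n-1}\{\tau(T^jp')-\tau(T^jp)\}=\int_{T^n\gamma}\lambda-\int_\gamma\lambda .
\end{equation}
Suppose that $x_j=x'_j$ for $|j|\le n$. Join $p(x)$ to $p(y,z')$ by an unstable arc, and $p(y,z')$ to $p(x')$ by a stable arc. By (B1), these arcs and their images under $T^R$ have length at most $C\theta^n$. So~\eqref{eq:variation} gives (G2). Applying~\eqref{eq:variation} to stable arcs and to backward images of unstable arcs, and letting $n\to\infty$, gives (C3). After rotating the $(r,\phi)$-plane through $\pi/4$, (C1) follows from (B1).

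To verify (C2) with $\alpha=\frac12$, let $\Sigma_\rho$ be the set of $x$ such that $p(x)$ is at distance at least $\rho^{1/2}$ from the boundary of the rectangle. Its complement has measure $O(\rho^{1/2})$. Take $\rho$ small, and take two such points at distance at most $\rho$. The unstable curves through them are graphs over a common interval $[s-s_1,s+s_1]$, where $s$ is the first coordinate of one of the points and $s_1\asymp\rho^{1/2}$. The curves are disjoint or equal, so we may suppose that the difference $h$ of the graph functions is nonnegative. Moreover $h(s)\le C\rho$ and $h'$ is Lipschitz. Thus
\[
0\le h(s\pm s_1)\le C\rho\pm s_1h'(s)+Cs_1^2,
\]
and so $|h'(s)|\le C\rho^{1/2}$. Stable curves are treated in the same way. Theorems~\ref{thm:classes}(i) and~\ref{thm:gap} now apply.

It remains to show that H\"older functions lie in $\cA$. Orbits are uniformly Lipschitz in $\Lambda$. By (C3), the points $\pi(x,u+\chi^s(x))$ with $z$ and $u$ fixed lie on the time-$u$ image of a converging wave front over the stable curve $\gamma^s_z$. For tangent vectors to such a front, $|dq|+|dv|$ does not increase along the flow~\cite[Chapter~3]{CM06}. At a collision in $S$, this quantity is at most $C(|dr|+|d\phi|)$. By time $u$, every point of the front has made at least $u/\sup\tau-C$ returns to $S$. So by (B1), the front has length at most $Ce^{-c_1u}$ for $u\ge0$, where $c_1>0$ is a constant. Reversing time gives the corresponding bound for unstable leaves. Hence $C^{\eta'}(\Lambda)$ is continuously contained in $\cA$ once $\eta\le\eta'\min\{1,c_1\}$.
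\end{pfof}

\begin{pfof}{Corollary~\ref{cor:limit}}
Since $\int_0^1g\circ F_t\,dt\in\cA$, it is enough to treat $S_n=\sum_{j=0}^{n-1}g\circ F_j$. By Theorem~\ref{thm:gap}(b), the operators $L^{(s)}v=L_1(e^{sg}v)$ form an analytic family on $\cB$, $s\in\mathbb C$, and
\[
\int e^{sS_n}d\mu=\langle(L^{(s)})^n1,1\rangle .
\]
By Theorem~\ref{thm:gap}(c) and analytic perturbation theory, there are $\rho<1$ and analytic functions $\Gamma$, $\Gamma_1$ vanishing at $0$ such that
\[
\int e^{sS_n}d\mu=e^{n\Gamma(s)+\Gamma_1(s)}\big(1+O(\rho^n)\big),
\]
uniformly in a complex neighbourhood of $0$. Also $\Gamma'(0)=\int g\,d\mu=0$. When $\Gamma''(0)>0$, an expansion of this form implies the stated Berry--Esseen bound by Hwang's quasi-power theorem~\cite{Hwang98}. It implies the stated large deviation limit by the local form of the G\"artner--Ellis theorem, see~\cite{HH01}.
\end{pfof}

\end{document}
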